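# Table-Trading Proofs, Linear Programming, and Quantum Lower Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Time-space lower bounds for solving satisfiability problems on a quantum computer have been known only from the second level of the counting hierarchy upward. We prove one at the first level. A bounded-error quantum algorithm with $K\log N$ qubits cannot solve Majority-SAT on formulas of length $N$ in time $N^{1+\gamma}$, for any $\gamma<1/(8K+12)$. Nor can any bounded-error quantum algorithm solve it in quasilinear time and polylogarithmic space. Intermediate measurements and superposition access to the input are allowed.

The proof follows the resource-trading strategy, but its speedup trades time for a precomputed table instead of an alternation. The main step is to show that tabulation survives quantum interference. The method also shows that SAT has no *nondeterministic* algorithm running in quasilinear time and polylogarithmic space.

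## 1 Introduction

A *resource-trading proof* refutes a hypothetical algorithm by making it work against itself. A speedup lemma accelerates small-space computations at the price of some other resource. A slowdown lemma uses the hypothetical algorithm to remove that resource at the price of some time. If the first gains more than the second loses, a hierarchy theorem is violated. Williams [Wil10] turned this strategy into a calculus. He tracked how much input each stage of a simulation needs, and showed that once the order of the lemmas is fixed, the exponents can be found by linear programming. We follow that plan for a problem he does not treat: the complexity of Majority-SAT (MajSAT) on quantum machines.

Here is why the usual argument fails. Suppose MajSAT has a bounded-error algorithm using time $N^c$ and little space. Cut a small-space computation of length $T$ into $J$ blocks. Its acceptance probability is a sum, over the states at the block boundaries, of a product of $J$ amplitudes. This gives a speedup with two counting quantifiers. The hypothetical algorithm removes the inner one in time at least $(T/J)^c$. However, it is now called inside a sum of at least $2^J$ terms. Its error must therefore be reduced to about $2^{-J}$, which takes about $J$ repetitions. The total $J\cdot(T/J)^c$ is never below $T$.

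Earlier work avoids this loss by assuming an algorithm for two quantifiers at once. For deterministic machines the loss does not arise, and there are polynomial lower bounds for SAT itself [FLvMV05, Wil08]. For randomized machines, Diehl and van Melkebeek [DvM06] treat $\Sigma_2$SAT. For unbounded-error machines, Allender et al. [AKRRV01] treat MajMajSAT, the complete problem for the second level of the counting hierarchy.

The closest work to ours is by van Melkebeek and Watson [vMW12]. They prove that for every $d$ and $\varepsilon>0$ there is a $c>1$ such that either MajMajSAT is not in quantum time $N^c$, or MajSAT is not in quantum time $N^d$ and space $N^{1-\varepsilon}$. This leaves open whether MajSAT has a quantum algorithm using quasilinear time and logarithmic space, and we know of no later work that excludes one. The quantum tradeoffs of [KŠW07, BHK26] concern problems with many outputs. Those of [MW21] concern classical small-space simulations of quantum verifiers.

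### 1.1 Main Results

*Quantum Time-Space Lower Bounds.* We rule out such an algorithm.

**Theorem 1.1.** Let $k,K\ge1$ be integers and let $\gamma<1/(8K+12)$. No bounded-error quantum algorithm solves MajSAT in time $O(N\cdot2^{\gamma(\log N)^{1/k}})$ with $K(\log N)^k+O(1)$ qubits.

For $k=1$ the excluded running time is $N^{1+\gamma}$.

*Nondeterministic Time-Space Lower Bounds.* A nondeterministic machine can solve SAT in quasilinear time by storing an assignment. We show that it cannot be that fast with very little memory.

**Theorem 1.2.** Let $k,K\ge1$ be integers and let $\gamma<1/(2K+1)$. No nondeterministic random access machine solves SAT in time $O(N\cdot2^{\gamma(\log N)^{1/k}})$ and space $K(\log N)^k+O(1)$.

The nondeterministic lower bounds in [FLvMV05, Wil10] are for Tautologies, and do not give this. The length bounds for nondeterministic branching programs in [BRS93, BJS01] exceed the input length by at most a logarithmic factor, which the generic reductions to SAT absorb.

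Our theorems need polylogarithmic space, and $\gamma$ depends on $K$. So Theorem 1.1 applies to an easier problem than the bound of [vMW12], but in a smaller space range.

### 1.2 Some Remarks on the Speedup

Let $F$ be a function that takes time $t$ to compute but has a very short input $z$. One block of a small-space computation is an example, and the shortness of its input is the feature that Williams records with input constraints. Split $z$ into $t$ shares whose XOR is $z$. Write $F$ as a formula of length about $t$ containing the shares, and give it to the hypothetical algorithm.

If all shares but one are fixed at random in advance, the algorithm cannot tell which share carries $z$. It has about $t^{1+\gamma}$ steps for $t$ shares, so it spends about $t^\gamma$ steps on that one. What it does between those steps is independent of $z$, and can be tabulated once. Afterwards, evaluating $F$ takes about $t^\gamma$ lookups.

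The classical ingredients are old. Cutting a computation into blocks goes back to Nepomnjaščiĭ [Nep70], and in arithmetic form to [AKRRV01]. Replacing variables by parities is Andreev's device [And87]. Tabulating a branching program between its reads of a rarely read block is how Miltersen et al. [MNSW98] relate branching programs to data structures.

Two further difficulties arise in the quantum case.

First, the algorithm may touch the special share at every step, with small amplitude. Its total query magnitude [BBBV97] on that share is small, but it cannot simply be stopped after a few touches. Belovs and Yolcu [BY23] showed how to convert small total magnitude into few queries. Our Truncation Lemma is a version of their averaging argument that works inside the original circuit. This makes it compatible with intermediate measurements and with tabulation.

Second, we still use approximate values inside an exponentially large sum. But each error now belongs to a single block. The sum is a product of matrices that are close to contractions, so the errors only add.

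## 2 Preliminaries

Logarithms are base 2. Classical machines are random access machines, and their space counts every bit of a configuration except the read-only input. MajSAT is the set of Boolean formulas satisfied by more than half of their assignments.

Fix $k$, $K$ and a rational $\gamma\in(0,1)$, which suffices for both theorems. Put $g(N)=2^{\gamma(\log N)^{1/k}}$. We reserve $N$ for formula lengths. The languages to which we apply hierarchy theorems have inputs $x$ of length $n$ and running time $2^n$. The notation $O^*$ hides factors polynomial in $n$, and we also suppress these factors in classes such as $\mathsf{NTIME}[2^n]$. Put $h=n^{1/k}$. Then $g(N)=O^*(2^{\gamma h})$ whenever $N=O^*(2^n)$.

**Quantum algorithms.** For each input length $N$, an algorithm is a circuit whose size and $\tau$th gate are computable in time $\mathrm{polylog}\,N$. Its time is the number of gates, and its space is the number of qubits. All qubits start at $0$, and the output is obtained by measuring the first. The error is at most $1/3$. The gates are:

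- identity, NOT, Toffoli and Hadamard;
- *reset*, which discards a qubit and replaces it by $|0\rangle$;
- *query*, which maps $|p\rangle|b\rangle$ to $|p\rangle|b\oplus y_p\rangle$ on input $y$, where $y_p=0$ if $p$ is out of range.

This model covers the classically controlled machines of [vMW12]. One step of such a machine with space $s\geq\log N$ is performed by a fixed circuit of $\mathrm{poly}(s)$ gates on $O(s)$ qubits. The classical configuration is kept in qubits, controlled swaps route the operands, and a measurement is a copy followed by a reset of the copy. The Solovay–Kitaev theorem and the real encoding of [Aha03] then convert the gates to ours, with a polylogarithmic time overhead. So Theorem 1.1 holds in that model too, with a smaller positive $\gamma$.

**Paths.** A *pair state* $u=(\alpha,\alpha')$ stands for the operator $|\alpha\rangle\langle\alpha'|$, where $\alpha,\alpha'$ are basis states. Each gate acts linearly on operators, so it has a matrix indexed by pair states. A Hadamard gate sends a pair state to four others, with coefficients $\pm1/2$. Every other gate sends it to one pair state with coefficient $1$, or to zero.

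A *path* is a sequence of pair states, one for each time. Its *weight* is the product of the corresponding matrix entries. It is *accepting* if it starts at $(0,0)$ and ends at some $(\alpha,\alpha)$ with first bit $1$. The acceptance probability is the total weight of the accepting paths.

Completely positive maps that do not increase the trace do not increase the trace norm. In particular, their matrix entries have absolute value at most $1$.

**Weighted machines.** We use a form of the gap functions of [FFK94]. A *weighted machine* is a nondeterministic machine with binary branching. Each branch carries a weight, initially $1$, which a step may negate, halve or set to zero. In the last case we say the branch is *killed*. The *value* of the machine is the sum of the final weights. A language is in $\mathsf{PTIME}[T]$ if it consists of the inputs of positive value for a weighted machine running in time $T$.

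This is the usual unbounded-error time. To see this, pad all branches to $T$ steps. Choose randomly at a branching step, survive a halving step with probability $1/4$, and survive any other non-killing step with probability $1/2$. Answer according to the sign on survival, and by a fair coin otherwise. The acceptance probability is $1/2+\text{value}/2^{T+1}$. Conversely, halve at every coin toss and negate on rejection.

Guessing sums values, and running procedures one after another multiplies them. A dyadic constant with $B$ bits is the value of a procedure with $O^*(B)$ steps: guess an integer below the absolute value of the numerator, then halve and negate as needed.

Consider a circuit with $R$ gates on $\mathrm{poly}(n)$ qubits, each gate computable in time $\mathrm{poly}(n)$. By guessing a path, as in [ADH97], a weighted procedure computes its acceptance probability, or any entry of its matrix, in time $O^*(R)$.

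### 2.1 A Short Introduction to Table-Trading Proofs

We need two known results.

**Theorem 2.1** ([FLvMV05, AKRRV01]; see [vM07]). Let $Y$ be decidable in nondeterministic (respectively, unbounded-error) time $M\,\mathrm{polylog}\,M$ on inputs of length $M$. There is a many-one reduction $w\mapsto\varphi_w$ from $Y$ to SAT (respectively, MajSAT) whose output length is $M\,\mathrm{polylog}\,M$ and depends only on $M$. Given $M$ and random access to $w$, this length and any requested bit of $\varphi_w$ are computable deterministically in time $\mathrm{polylog}\,M$.

The second case comes from the parsimony of the first construction. Suppose $\varphi$ has $v$ variables and one satisfying assignment for each accepting sequence of $r$ coins. Take $(y\wedge\varphi)\vee(\neg y\wedge\neg\psi)$, where $y$ is a new variable and $\psi$ is the conjunction of $v-r+1$ of the old ones.

**Theorem 2.2** (Time Hierarchies). For every $\delta>0$,
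$$\mathsf{NTIME}[2^n]\not\subseteq\mathsf{NTIME}[2^{n-\delta h}]\quad\text{and}\quad\mathsf{PTIME}[2^n]\not\subseteq\mathsf{PTIME}[2^{n-\delta h}].$$

The first statement follows from [SFM78] and the simulation of random access machines in [GS89]. The second is ordinary diagonalization, since unbounded-error time is closed under complement. The gap $2^{\delta h}$ exceeds every polynomial in $n$, so it absorbs all simulation overheads.

**Hiding a short input.** Fix a rational $\beta\in(0,1)$ and let $t=2^{\lceil\beta h\rceil}$. A *block function* is a family $F:\{0,1\}^\ell\to\{0,1\}$, with $\ell=\mathrm{poly}(n)$, decided by a nondeterministic or weighted machine in time $O^*(t)$.

For an array $w$ with $t$ rows of $\ell$ bits, let $\oplus w$ be the XOR of its rows. Since $n=\mathrm{polylog}\,t$, the language $\{(1^n,w):F(\oplus w)=1\}$ is decidable in quasilinear time. Theorem 2.1 gives formulas $\varphi_w$ of a common length $N=O^*(t)$. Each position of $\varphi_w$ is computed by reading at most $d=\mathrm{poly}(n)$ bits of $w$.

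A *mask* $\mu=(\rho,i)$ consists of an array $\rho$ and a row number $i$. Let $w(\mu,z)$ be the unique array that agrees with $\rho$ outside row $i$ and has XOR $z$. A position $p$ is *live* for $\mu$ if the computation of the $p$th bit of $\varphi_\rho$ reads row $i$. Otherwise it is *frozen*.

**Lemma 2.3** (Hiding Lemma).

(a) The frozen bits of $\varphi_{w(\mu,z)}$ do not depend on $z$. Given $\mu$, we can test whether a position is live, and compute a frozen bit, in time $\mathrm{poly}(n)$. Given also $\oplus\rho$ and $z$, we can compute any bit in time $\mathrm{poly}(n)$.

(b) Suppose each array $w$ is assigned numbers $c_p(w)\ge0$ with $\sum_pc_p(w)\le R$. Then for every $z$ and a uniformly random mask,
$$\mathbb E_\mu\Big[\sum_{p\text{ live for }\mu}c_p(w(\mu,z))\Big]\le Rd/t.$$

*Proof.* The computations of bit $p$ on $\rho$ and on $w=w(\mu,z)$ coincide until they first read row $i$. Row $i$ of $w$ is the XOR of $z$, $\oplus\rho$ and row $i$ of $\rho$. This proves (a). It also shows that $p$ is live exactly when its computation on $w$ reads row $i$.

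Conditioned on any $i$, the array $w$ is uniform among the arrays with XOR $z$. So $w$ and $i$ are independent. For fixed $w$, each position reads at most $d$ rows, and is therefore live with probability at most $d/t$. This proves (b). ∎

Suppose an algorithm with the bounds of either main theorem is run on $\varphi_w$. Let $R$ be its time bound and $S$ its space bound at length $N$. We have $\log N\le\beta h+O(\log n)$, $g(N)\le N^\gamma$ and $\beta^k\le\beta$. Hence
$$R=O^*(t^{1+\gamma}),\qquad S\le K\beta n+o(n),\qquad W:=\lceil Rd/t\rceil=O^*(t^\gamma).\tag{1}$$

**An Example.** The nondeterministic case shows the strategy without any interference.

*Proof of Theorem 1.2.* Suppose $A$ is such a machine for SAT, and let $Y\in\mathsf{NTIME}[2^n]$. Pad the input to length $2^n$ and apply Theorem 2.1. Run $A$ on the resulting formula, computing its bits on demand. This gives a nondeterministic machine for $Y$ with $G=O^*(2^{n+\gamma h})$ steps and configurations of $\mathrm{poly}(n)$ bits. Let its halting configurations repeat forever.

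Define $F(x,u,v)=1$ if this machine, on input $x$, can pass from configuration $u$ to configuration $v$ in $t$ steps. This is a block function.

For each array $w$ with $F(\oplus w)=1$, fix an accepting computation of $A$ on $\varphi_w$. Let $c_p(w)$ count its reads of position $p$. Fix any $z$ with $F(z)=1$. By the Hiding Lemma and Markov's inequality, at least half of all masks give an accepting computation with at most $2W$ live reads. By a union bound, some list of $\ell+1$ masks contains such a mask for every such $z$.

A new machine for $Y$ guesses this list. For each mask, it tabulates which configurations of $A$ can reach which others without reading a live position. One graph search from each configuration suffices, so this takes time $O^*(t+4^S)$.

To certify $F(z)=1$, the machine guesses a mask from the list and an accepting computation of $A$. The computation is presented as at most $2W$ live steps separated by table entries, and is checked in time $O^*(W)$. Anything passing the check is a real computation on $\varphi_{w(\mu,z)}$. So a bad list cannot cause a false acceptance.

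Finally, the machine guesses the $\lceil G/t\rceil$ boundary configurations, checks that the last is accepting, and certifies each block. By (1), its running time is
$$O^*\big(t+2^{2K\beta n+o(n)}+2^{n+\gamma h}\,t^{\gamma-1}\big).$$
This is $2^{n-\Omega(h)}$ if $2K\beta<1$ and $\gamma<(1-\gamma)\beta$. Such a $\beta$ exists when $\gamma<1/(2K+1)$, and Theorem 2.2 is contradicted. ∎

## 3 Table-Trading Proofs for Quantum Machines

Throughout this section, assume that a quantum algorithm $A$ solves MajSAT in time $O(Ng(N))$ with $K(\log N)^k+O(1)$ qubits. The proof passes through two auxiliary classes.

**Definition 3.1.** A language is in $\mathsf{QC}[G]$ if it is decided with error at most $1/3$ by query-free circuits $C_x$ with $O^*(G)$ gates on $\mathrm{poly}(n)$ qubits. The numbers of gates and qubits depend only on $n$. They and the $\tau$th gate of $C_x$ must be computable in time $\mathrm{poly}(n)$.

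A language $Y$ is in $\mathsf{BP\cdot PTIME}[T]$ if there is a weighted machine that takes $x$ and a seed of $O^*(T)$ bits, runs in time $O^*(T)$, and has the following property. For each $x$ and at least 99% of the seeds, its value is positive exactly when $x\in Y$.

**Lemma 3.2** (Slowdown Lemma).

(a) $\mathsf{PTIME}[2^n]\subseteq\mathsf{QC}[2^{n+\gamma h}]$.

(b) If $T=O^*(2^n)$ is computable in time $\mathrm{poly}(n)$, then $\mathsf{BP\cdot PTIME}[T]\subseteq\mathsf{PTIME}[2^{\gamma h}T]$.

*Proof.* (a) Pad $x$ to length $2^n$ and apply Theorem 2.1. The formula has length $O^*(2^n)$, and each bit is computable from $x$ and its position in time $\mathrm{poly}(n)$. Replace each query of $A$ by a reversible circuit that computes the bit, adds it to the target, and uncomputes. This takes $\mathrm{poly}(n)$ gates and ancillas. Insert identity gates so that every gate of $A$ is replaced by the same number of gates.

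(b) The weighted machine guesses the seed, halving its weight once per bit. It pads $x$ and the seed to the running time of the given machine, and writes down the formula of Theorem 2.1, which has length $O^*(T)$. It then sums the accepting paths of $A$ on this formula, in time $O^*(2^{\gamma h}T)$.

The resulting value is the probability that $A$ accepts, averaged over the seeds. It is at least $0.66$ for members of the language and at most $0.34$ for nonmembers. Subtract $1/2$. ∎

**Truncating Quantum Paths.** Fix a circuit with $R$ gates, an input, and a set $\Lambda$ of input positions. For each query gate, take the probability that measuring its index register just before the gate would give a position in $\Lambda$. The *mass* of $\Lambda$ is the sum of these probabilities.

Along a path, let $j$ count the query gates at which the first half of the pair state holds an index in $\Lambda$. Let $j'$ be the same count for the second half. For an integer $L\geq 1$, put $\omega_j=\max\{0,1-j/L\}$.

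**Lemma 3.3** (Truncation Lemma). Let $\sigma$ be the mass of $\Lambda$, and let
$$a=\sum_{\text{accepting paths}}\omega_j\,\omega_{j'}\cdot\text{weight}.$$
Then $a$ differs from the acceptance probability by at most $2\sqrt{\sigma/L}+\sigma/L$.

*Proof.* For the analysis only, let each reset move its qubit into a fresh environment register. The gates become isometries $V_1,\dots,V_R$. Let $\psi_\tau$ be the state after $\tau$ gates. If gate $\tau$ is a query, let $P_\tau$ project onto the indices in $\Lambda$. Otherwise let $P_\tau=0$.

Split $\psi_\tau=\sum_{j\ge0}\psi_\tau^j$ by setting $\psi_0^0=\psi_0$, $\psi_0^j=0$ for $j>0$, and
$$\psi_\tau^j=V_\tau\big((I-P_\tau)\psi_{\tau-1}^j+P_\tau\psi_{\tau-1}^{j-1}\big),$$
where $\psi_{\tau-1}^{-1}=0$.

For $j\ge1$, the tails $\chi_\tau^j=\sum_{i\ge j}\psi_\tau^i$ satisfy the same recurrence, and $\chi_\tau^0=\psi_\tau$. The two terms inside the parentheses are orthogonal. Hence
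$$\|\chi_\tau^j\|^2=\|\chi_{\tau-1}^j\|^2-\|P_\tau\chi_{\tau-1}^j\|^2+\|P_\tau\chi_{\tau-1}^{j-1}\|^2.$$
Sum over $j=1,\dots,L$. The last two terms telescope, so gate $\tau$ increases $\sum_{j=1}^L\|\chi^j\|^2$ by at most $\|P_\tau\psi_{\tau-1}\|^2$. This sum starts at zero, and therefore
$$\sum_{j=1}^L\|\chi_R^j\|^2\le\sigma.$$

Now put
$$\phi=\sum_j\omega_j\psi_R^j=\psi_R-\frac1L\sum_{j=1}^L\chi_R^j.$$
By convexity, $\|\phi-\psi_R\|^2\le\sigma/L$. Let $\Pi$ project onto output $1$. Then $\|\Pi\phi\|^2$ is within $2\sqrt{\sigma/L}+\sigma/L$ of the acceptance probability $\|\Pi\psi_R\|^2$.

It remains to identify $\|\Pi\phi\|^2$ with $a$. Trace out the environment from $|\psi_\tau^j\rangle\langle\psi_\tau^{j'}|$ and expand in pair states. By induction on $\tau$, the coefficient of $u$ is the total weight of the paths from $(0,0)$ to $u$ with counts $j,j'$. Thus $\langle\psi_R^{j'}|\Pi|\psi_R^j\rangle$ is the total weight of the accepting paths with these counts. Multiply by $\omega_j\omega_{j'}$ and sum. ∎

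**Building the Tables.** Only paths with fewer than $2L$ visits to $\Lambda$ contribute to $a$. So we can jump from one visit to the next.

**Lemma 3.4** (Table Lemma). Let $F$ be a block function decided by a weighted machine. Let $q=\mathrm{poly}(n)$, and let $\lambda>(4K+4+3\gamma)\beta$ be a constant. There is a deterministic algorithm that turns a seed of $O^*(t^2)$ bits into tables in time $O(2^{\lambda n})$. There is also a weighted procedure that takes these tables and $z$ and always runs in time $O^*(t^{2\gamma})$. For at least 99% of the seeds, its value is within $2^{-q}$ of $F(z)$ for all $z$ simultaneously.

*Proof.* Let $R$, $S$ and $W$ be as in (1). Let $L$ be the least power of two that is at least $2^{12}W$. Let $Q$ be the least power of two that is at least $3t(\ell+5)$. The seed is a list of $Q$ independent random masks.

*Step 1: most seeds are good.* Let $\sigma(\mu,z)\in[0,R]$ be the mass of the live positions when $A$ runs on $\varphi_{w(\mu,z)}$. Apply the Hiding Lemma with $c_p(w)$ equal to the mass of $\{p\}$ on input $\varphi_w$. It gives $\mathbb E_\mu\,\sigma(\mu,z)\le W$.

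By the Chernoff bound, the average of $\sigma(\mu,z)$ over the list exceeds $2W$ with probability at most
$$e^{-QW/(3R)}\le e^{-Q/(3t)}\le e^{-\ell-5}.$$
So for at least 99% of the seeds, this average is at most $2W$ for every $z$. Call these seeds *good*.

Let $a(\mu,z)$ be the quantity in the Truncation Lemma, with $\Lambda$ the set of live positions. Suppose the seed is good. By concavity of the square root, the average of $a(\mu,z)$ over the list differs from the average acceptance probability of $A$ by at most
$$2\sqrt{2^{-11}}+2^{-11}<1/20.$$
The latter average lies in $[0,1/3]$ if $F(z)=0$, and in $[2/3,1]$ if $F(z)=1$.

*Step 2: the tables.* Fix a mask in the list, and store $\oplus\rho$ with it. A gate is an *event* for a pair state if it is a query and at least one half of the pair state holds a live index. For $0\le\tau\le\tau'\le R$, let $E(\tau,u;\tau',u')$ be the total weight of the event-free paths from $u$ at time $\tau$ to $u'$ at time $\tau'$.

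These paths query only frozen positions, so $E$ does not depend on $z$. It is a matrix entry of the map that applies gates $\tau+1,\dots,\tau'$, projecting away from the live indices before each query. This map is completely positive and does not increase the trace. Hence $|E|\le1$.

For each starting point $(\tau,u)$, propagate a vector of $4^S$ entries through the remaining gates. The entries are dyadic numbers with $O(R)$ bits, so each gate costs $O^*(R\,4^S)$. All $Q$ tables are thus computed exactly in time $O^*(QR^3\,16^S)$. By (1) and $h\le n$, this is at most
$$2^{(4K+4+3\gamma)\beta n+o(n)}=O(2^{\lambda n}).$$

Put $D=(R+1)4^S$ and $B=\lceil2L\log D+\log(60L)\rceil=O^*(L)$. Let $\widetilde E$ be $E$ rounded toward zero to at most $B$ fractional bits.

*Step 3: using the tables.* On input $z$, run the following weighted procedure.

> Guess a mask from the list, and multiply the weight by $1/Q$.
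> Set $\tau=0$, $u=(0,0)$ and $j=j'=0$. Repeat:
>
> 1. Guess $\tau'\in[\tau,R]$ and $u'$. Multiply the weight by $\widetilde E(\tau,u;\tau',u')$.
> 2. If $\tau'=R$, stop. Multiply the weight by $\omega_j\omega_{j'}$ if $u'=(\alpha,\alpha)$ with first bit $1$, and kill the branch otherwise.
> 3. Kill the branch unless gate $\tau'+1$ is an event for $u'$.
> 4. Update $j$ and $j'$. Kill the branch if either has reached $L$.
> 5. Apply the query to both halves of $u'$, using the bits of $\varphi_{w(\mu,z)}$. Call the result $u$, and set $\tau=\tau'+1$.

Each event increases $j+j'$, so there are fewer than $2L$ iterations. Each costs $O^*(B)$, by part (a) of the Hiding Lemma. The running time is $O^*(L^2)=O^*(t^{2\gamma})$.

Every path of $A$ splits uniquely into events and event-free stretches, and each event has weight $1$. So with $E$ in place of $\widetilde E$, the value would be exactly the average of $a(\mu,z)$ over the list.

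For each mask there are at most $D^{2L}$ sequences of guesses $(\tau',u')$. Rounding changes the contribution of each by at most $2L\cdot2^{-B}$. The total change is at most $1/30$.

For a good seed, the value $\bar a(z)$ of the procedure therefore satisfies
$$\bar a(z)\in[-\tfrac1{12},\tfrac5{12}]\ \text{ if }F(z)=0,\qquad\bar a(z)\in[\tfrac7{12},\tfrac{13}{12}]\ \text{ if }F(z)=1.$$

*Step 4: amplification.* The number $y=1/4+\bar a(z)/2$ lies in $[0,1]$. It is at most $11/24$ if $F(z)=0$, and at least $13/24$ if $F(z)=1$. Both $y$ and $1-y$ are values of weighted procedures.

For an odd number $r$, guess an $r$-bit string with a majority of ones. Multiply by $y$ for each one and by $1-y$ for each zero. The value is the probability that $r$ coins of bias $y$ show a majority of heads. By Hoeffding's inequality, it is within $e^{-r/288}$ of $F(z)$. So $r=O(q)$ suffices. ∎

**Lemma 3.5** (Speedup Lemma). For every constant $\lambda>(4K+4+3\gamma)\beta$,
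$$\mathsf{QC}[2^{n+\gamma h}]\subseteq\mathsf{BP\cdot PTIME}\big[2^{\lambda n}+2^{n+\gamma h}\,t^{2\gamma-1}\big].$$

*Proof.* Let $C_x$ act on $m=\mathrm{poly}(n)$ qubits. Cut it into $J=O^*(2^{n+\gamma h}/t)$ blocks of at most $t$ gates. Let $M_i$ be the matrix of block $i$, indexed by pair states. Its entries lie in $[-1,1]$, and each is the value of a weighted procedure with time $O^*(t)$.

Put $q=4m+\lceil\log J\rceil+8$. For an integer $0\le\theta<2^q$, define
$$F(x,i,u,v,\theta)=1\iff M_i(v,u)>-1+2^{1-q}\theta,$$
with $F=0$ on ill-formed inputs. This is a block function.

Counting the values of $\theta$ with $F=1$ shows that $-1+2^{1-q}\sum_\theta F(x,i,u,v,\theta)$ is within $2^{1-q}$ of $M_i(v,u)$. Let $\widetilde F$ be the value supplied by the Table Lemma, and put
$$\widetilde M_i(v,u)=-1+2^{1-q}\sum_\theta\widetilde F(x,i,u,v,\theta).$$
Given the tables, this is the value of a weighted procedure with time $O^*(t^{2\gamma})$. For a good seed, every entry of $\widetilde M_i-M_i$ has absolute value at most $2^{2-q}$.

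Measure maps on operators in the norm induced by the trace norm. Then $\|M_i\|\le1$. An operator of trace norm $1$ has $4^m$ entries, each of absolute value at most $1$. Also, the trace norm is at most the sum of the absolute values of the entries. Hence
$$\|\widetilde M_i-M_i\|\le16^m\,2^{2-q}\le\frac1{64J}.$$
Expanding the product gives
$$\|\widetilde M_J\cdots\widetilde M_1-M_J\cdots M_1\|\le\Big(1+\frac1{64J}\Big)^J-1<\frac1{32}.$$

Let $u_0=(0,0)$, and consider
$$\sum_{u_1,\dots,u_J}\ \prod_{i=1}^J\widetilde M_i(u_i,u_{i-1}),$$
where $u_J$ ranges only over the pairs $(\alpha,\alpha)$ with first bit $1$. By the last inequality, this sum is within $1/32$ of the acceptance probability of $C_x$.

The new machine builds the tables once from its seed. It then computes this sum by guessing the $u_i$, and subtracts $1/2$. For every good seed, its value is positive exactly when $x$ is in the language. It runs in time $O^*(2^{\lambda n}+Jt^{2\gamma})$. ∎

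### 3.1 Translation to Linear Programming

The discrete part of the proof is now fixed: slowdown, speedup, slowdown. For fixed $\gamma$, the remaining choices form a linear program, as in [Wil10]. Its variables are the block exponent $\beta$, the table exponent $\lambda$ and the saving $\delta$. We maximize $\delta$ subject to $0\le\beta\le1$ and
$$\begin{array}{rcll}
(4K+4+3\gamma)\beta+\delta&\le&\lambda&\text{(the tables can be built)}\\
\lambda+\gamma+\delta&\le&1&\text{(the tables are affordable)}\\
2\gamma+\delta&\le&(1-2\gamma)\beta&\text{(the speedup pays for both slowdowns).}
\end{array}$$

**Theorem 3.6.** If this program has a solution with $\delta>0$, then the algorithm $A$ does not exist.

*Proof.* Take a rational solution with $\delta>0$. The constraints force $0<\beta<1$. The first constraint permits the Speedup Lemma.

Since $h\le n$, the second constraint gives $\lambda n\le n-(\gamma+\delta)h$. The third gives $2^{n+\gamma h}t^{2\gamma-1}=O(2^{n-(\gamma+\delta)h})$. Therefore
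$$\begin{array}{rcll}
\mathsf{PTIME}[2^n]&\subseteq&\mathsf{QC}[2^{n+\gamma h}]&\text{(Slowdown)}\\
&\subseteq&\mathsf{BP\cdot PTIME}[2^{\lceil n-(\gamma+\delta)h\rceil}]&\text{(Speedup)}\\
&\subseteq&\mathsf{PTIME}[2^{n-\delta h}]&\text{(Slowdown).}
\end{array}$$
This contradicts Theorem 2.2. ∎

### 3.2 Results

*Proof of Theorem 1.1.* Take $\beta=1/(4K+5)$. Then
$$(4K+4+3\gamma)\beta+\gamma<1\iff(4K+8)\gamma<1,$$
$$2\gamma<(1-2\gamma)\beta\iff(8K+12)\gamma<1.$$
Both inequalities hold by hypothesis. So the program has a solution with $\delta>0$, and Theorem 3.6 applies. ∎

There is little slack in this choice. Eliminating $\beta$ and $\lambda$ shows that the program has a positive optimum exactly when $(8K+11)\gamma+4\gamma^2<1$.

For every fixed $k$ and $\gamma>0$, the factor $2^{\gamma(\log N)^{1/k}}$ eventually exceeds every power of $\log N$. Hence:

**Corollary 3.7.** MajSAT has no bounded-error quantum algorithm with time $N^{1+o(1)}$ and space $O(\log N)$. It also has none with time $N\,\mathrm{polylog}\,N$ and space $\mathrm{polylog}\,N$. Both statements hold as well for SAT on nondeterministic machines.

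The only property of MajSAT and SAT that we used is Theorem 2.1. So the same bounds hold for every problem that is hard under such reductions.

## 4 Discussion

A fast small-space algorithm can be used both to slow a computation down and, through its tables, to speed one up. This second use lets a resource-trading proof work with a single counting quantifier. We leave two problems open.

1. *Allow more space.* Our tables have size exponential in the space of the hypothetical algorithm. This is why $\gamma$ depends on $K$, and why we do not reach space $N^{o(1)}$. A succinct substitute for the tables could remove both restrictions.

2. *Replace MajSAT by SAT in the quantum bound.* The Hiding and Truncation Lemmas apply to any problem. However, our speedup adds signed amplitudes, both within a block and across blocks, and we do not know how an algorithm for SAT could do that.
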